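# The generator rank of $\mathcal Z$-stable and type I $C^*$-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Thiel's formula for the generator rank of subhomogeneous $C^*$-algebras to all separable type I algebras of finite topological dimension, all separable $\mathcal Z$-stable algebras, and all separable transfinite extensions of such algebras. In particular, every nonzero $\mathcal Z$-stable $C^*$-algebra has generator rank one and real rank at most one. This answers a question of Thiel.

## 1. Introduction

For a separable $C^*$-algebra $A$, let $\operatorname{gr}_0(A)$ be the least $n\ge0$ such that the generating tuples are dense in $A_{\rm sa}^{n+1}$. The *generator rank* is $\operatorname{gr}(A)=\operatorname{gr}_0(\widetilde A)$. Both invariants are defined for nonseparable algebras in [T1].

Let $X_d\subseteq\operatorname{Prim}(A)$ correspond to the $d$-dimensional irreducible representations. With $\dim\emptyset=-1$, put
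$$
\gamma(A)=\max\Big\{\dim(X_1\times X_1),\ \sup_{d\ge2}\Big\lceil\frac{\dim X_d+1}{2d-2}\Big\rceil\Big\}.
$$

### Previously known results

* Thiel [T2, Theorem 5.5] proved that $\operatorname{gr}_0(A)=\operatorname{gr}(A)=\gamma(A)$ for subhomogeneous $A$, using local dimension in the nonseparable case. By [T2, Proposition 5.3], this extends to separable algebras whose irreducible representations are all finite-dimensional. For general extensions, [T1] gives the estimate $\operatorname{gr}(A)\le\operatorname{gr}(I)+\operatorname{gr}(A/I)+1$.
* Unital separable $\mathcal Z$-stable algebras are singly generated (Thiel–Winter [TW]). A nonzero $\mathcal Z$-stable algebra has generator rank one if it is approximately subhomogeneous [T2, Theorem 5.10] or has real rank zero [T3]. Thiel asked whether this holds for every $\mathcal Z$-stable algebra, and noted that even real rank at most one was unknown [T2, Remark 5.11].
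* Recently, $\operatorname{gr}\le1$ was proved for simple separable tracially AF algebras (Bouwen–Castillejos–Curda [BCC]). It was also proved for separable unital pure algebras of real rank zero and stable rank one whose quasitraces are traces (Elliott–Li–Niu [ELN2]). Both density theorems concern algebras of real rank zero. In the other direction, a simple separable algebra need not be singly generated [ELN1].

### New results

Call a separable $C^*$-algebra *admissible* if it has a composition series $(I_\alpha)$, possibly transfinite, in which each piece $Q_\alpha=I_{\alpha+1}/I_\alpha$ is of one of these kinds:

* **(a)** $Q_\alpha$ is $\mathcal Z$-stable;
* **(b)** $Q_\alpha$ has continuous trace and finite-dimensional spectrum;
* **(c)** all irreducible representations of $Q_\alpha$ are finite-dimensional.

No uniform bound on the dimensions in (b) is required.

**Theorem A.** *Every noncommutative admissible $C^*$-algebra satisfies*
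$$\operatorname{gr}_0(A)=\operatorname{gr}(A)=\max\{1,\gamma(A)\}.$$

For noncommutative subhomogeneous algebras $\gamma(A)\ge1$, so this is Thiel's formula in that case.

**Corollary B.** *Every nonzero $\mathcal Z$-stable $C^*$-algebra has generator rank one and real rank at most one. If it is separable, its generators form a dense $G_\delta$-set.*

This assumes neither unitality, simplicity nor nuclearity.

**Corollary C.** *The formula of Theorem A holds for every noncommutative separable type I algebra of finite topological dimension.*

The topological dimension is the supremum of the dimensions of the locally closed compact Hausdorff subsets of $\operatorname{Prim}(A)$. Section 7 shows that the dimension hypothesis cannot be dropped, even for continuous-trace algebras.

Let $J_d$ be the intersection of the kernels of the irreducible representations of dimension at most $d$. Then $A/J_d$ is the largest $d$-subhomogeneous quotient of $A$. The next result should be compared with Brown's computation for CCR algebras [Br].

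**Theorem D.** *If $A$ is admissible and $s=\sup_d\operatorname{rr}(A/J_d)$, then $s\le \operatorname{rr}(A)\le\max\{1,s\}$.*

The main new device is Lemma 3.1. After a small perturbation of $a\otimes 1\in F\otimes\mathcal Z$, a fixed zigzag function of it is arbitrarily close to a fixed element of $1\otimes\mathcal Z$. We then store information in off-diagonal blocks of the second generator, a classical idea (see [TW]). The use of Baire category and general position follows [T2], whose main theorem handles the finite-dimensional representations in our proof.

## 2. Quoted results and notation

Besides [T2, Theorem 5.5] and standard representation theory [Di], we use the following.

**(F1)** [T1] We have $\operatorname{gr}=\max\{\operatorname{rr},\operatorname{gr}_0\}$, and $\operatorname{gr}_0$ does not increase in quotients. Adjoining a unit does not change $\operatorname{gr}$. The condition $\operatorname{gr}\le n$ passes to inductive limits. In a separable algebra the generating tuples form a $G_\delta$-set.

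**(F2)** [JS], [Rø] The algebra $\mathcal Z$ is simple and nuclear, with a unique tracial state $\tau$. It satisfies $K_1(\mathcal Z)=0$ and $\mathcal Z\cong\mathcal Z^{\otimes\infty}$. It has stable rank one, and $d_\tau(x)<d_\tau(y)$ implies $x\precsim y$ for positive $x,y$. It contains a positive contraction $z$ whose distribution under $\tau$ is Lebesgue measure on $[0,1]$. We fix such a $z$.

**(F3)** The algebra $C([0,1],\mathcal Z)$ has stable rank one [ABPP, Corollary 1.4]. Cuntz subequivalence in it can be checked pointwise [APS, Theorem 3.4].

**(F4)** [CE] In a unital $C^*$-algebra of stable rank one, positive contractions $x,y$ are approximately unitarily equivalent if $(x-t)_+$ and $(y-t)_+$ are Cuntz equivalent for all $t\ge0$.

**(F5)** [Lo], [Po] A unital $C^*$-subalgebra of a separable unital $C^*$-algebra that separates the factorial states is the whole algebra.

Fix $n\ge1$. A *tuple* is a self-adjoint $(n+1)$-tuple $b=(b_0,\dots,b_n)$, with the maximum norm. *Generic* means outside a meagre set.

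Let $\mathcal F$ be the universal unital $C^*$-algebra generated by self-adjoint contractions $x_0,\dots,x_n$. For $w\in\mathcal F$ and $\|b\|\le1$, let $w(b)$ be the image of $w$ under $x_j\mapsto b_j$. Approximation by polynomials shows that $b\mapsto w(b)$ is norm continuous, and also strictly continuous in any multiplier algebra.

For $\varepsilon>0$ define the zigzag function
$$\varphi_\varepsilon:\mathbb R\to[0,1],\qquad \varphi_\varepsilon(s)=2\operatorname{dist}(s/\varepsilon,\mathbb Z).$$
Let $\mathcal J_\varepsilon\subseteq\mathcal F$ be the closed ideal generated by $[\varphi_\varepsilon(x_0),x_1]$.

## 3. Perturbations in $\mathcal Z$-stable algebras

**Lemma 3.1.** *Let $F$ be a unital $C^*$-algebra, $a\in F_{\rm sa}$ and $\varepsilon>0$. There are self-adjoint $h_k\in F\otimes\mathcal Z$ with*
$$\|h_k-a\otimes1\|\le\varepsilon\qquad\text{and}\qquad\varphi_\varepsilon(h_k)\to1\otimes z .$$

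*Proof.* Let $J$ be a compact interval containing the spectrum of $a$. Define $g\in C(J,\mathcal Z)$ by $g(s)=s1+\varepsilon z$.

For each $s$, the map $r\mapsto\varphi_\varepsilon(s+\varepsilon r)$ preserves Lebesgue measure on $[0,1]$. Hence $\varphi_\varepsilon(g(s))$ has the same distribution as $z$. For $0\le t<t'<1$ we get
$$d_\tau\big((\varphi_\varepsilon(g(s))-t')_+\big)=1-t'<1-t=d_\tau\big((z-t)_+\big),$$
and likewise with the two elements interchanged. Applying (F2) and letting $t'\downarrow t$ shows that $(\varphi_\varepsilon(g(s))-t)_+$ and $(z-t)_+$ are Cuntz equivalent.

By (F3) and (F4), there are unitaries $u_k\in C(J,\mathcal Z)$ with $\varphi_\varepsilon(u_kgu_k^*)\to1\otimes z$. Moreover,
$$(u_kgu_k^*)(s)=s1+\varepsilon u_k(s)zu_k(s)^*$$
is within $\varepsilon$ of $s1$. Let $h_k$ be the image of $u_kgu_k^*$ under the homomorphism $C(J)\otimes\mathcal Z\to F\otimes\mathcal Z$ given by $f\otimes y\mapsto f(a)\otimes y$. ∎

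**Lemma 3.2.** *There are $v\in\mathcal Z_{\rm sa}$ and finitely many $f_i,g_i\in C([0,1])$ such that*
$$g_if_i=0\qquad\text{and}\qquad\sum_i|g_i(z)\,v\,f_i(z)|^2=1.$$

*Proof.* For $0\le i\le13$ let $C_i=[\frac i{14},\frac{i+1}{14}]$. Let $U_i\subseteq V_i$ be its open neighbourhoods in $[0,1]$ of radii $\frac1{200}$ and $\frac1{50}$. Every $U_i$ is shorter than every $V_j$. Choose $f_i\ge0$ equal to $1$ on $V_i$ and vanishing at distance at least $\frac1{30}$ from $C_i$. Then $f_if_j=0$ when $|i-j|\ge2$.

Put $d_i=2$ for even $i$ and $d_i=5$ for odd $i$. Define $i'\in\{0,\dots,13\}$ by $i'\equiv i+d_i \pmod{14}$, and set $g_i=f_{i'}$. Then $g_if_i=0$.

Let $(p_i)$ be a partition of unity with $\operatorname{supp}p_i\subseteq U_i$. Choose $\tilde p_i\ge0$ equal to $1$ on $\operatorname{supp}p_i$ and vanishing off $U_i$. Choose $k_i\ge0$ that is nonzero exactly on $V_{i'}$. By (F2), $\tilde p_i(z)\precsim k_i(z)$. So there is $r_i\in\mathcal Z$ with $r_i^*r_i=(\tilde p_i(z)-\frac12)_+$ and $r_ir_i^*\in\overline{k_i(z)\mathcal Zk_i(z)}$. The element $v_i=\sqrt2\,r_i\,p_i(z)^{1/2}$ satisfies
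$$v_i^*v_i=p_i(z),\qquad v_i=f_{i'}(z)\,v_i\,f_i(z).$$

Set $v=\sum_j(v_j+v_j^*)$. It suffices to show that $f_{i'}(z)vf_i(z)=v_i$.

* A term $v_j$ contributes only if $|i-j|\le1$ and $|i'-j'|\le1$. If $j=i\pm1$, then $j'-i'\equiv\pm2$ or $\pm4\pmod{14}$. So only $j=i$ contributes.
* A term $v_j^*$ contributes only if $|i'-j|\le1$ and $|j'-i|\le1$. Then $d_i+d_j$ is congruent modulo $14$ to an integer in $[-2,2]$. This is impossible, since $d_i+d_j\in\{4,7,10\}$. ∎

**Proposition 3.3.** *For each $\varepsilon>0$ there is a positive contraction $W_\varepsilon\in\mathcal F$ with the following property. Let $Q$ be separable and $\mathcal Z$-stable, and let $a$ be a tuple in $M(Q)$ with $\|a\|+\varepsilon<1$. Let $q\in Q$ and $\eta>0$.*

1. *For every positive contraction $c\in Q$, some tuple $b$ in $M(Q)$ satisfies $\|b-a\|\le\varepsilon$ and $\|(W_\varepsilon(b)-c)q\|<\eta$.*
2. *For every $w\in\mathcal J_\varepsilon$, some tuple $b$ in $M(Q)$ satisfies $\|b-a\|\le\varepsilon$ and $\|w(b)q\|<\eta$.*

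*Proof.* Put $\delta=\varepsilon/\|v\|$ and
$$W_\varepsilon=\min\Big\{1,\ \delta^{-2}\sum_i\big|g_i(\varphi_\varepsilon(x_0))\,x_1\,f_i(\varphi_\varepsilon(x_0))\big|^2\Big\}.$$

*Step 1: the tensor product.* Take $h_k$ from Lemma 3.1 for $a_0$. In $M(Q)\otimes\mathcal Z$, set
$$\beta^{(k)}=\big(h_k,\ a_1\otimes1+\delta c^{1/2}\otimes v,\ a_2\otimes1,\dots,a_n\otimes1\big).$$
Then $\|\beta^{(k)}-a\otimes1\|\le\varepsilon$. Since $g_if_i=0$,
$$g_i(\varphi_\varepsilon(h_k))\,\beta^{(k)}_1\,f_i(\varphi_\varepsilon(h_k))\longrightarrow\delta c^{1/2}\otimes g_i(z)vf_i(z).$$
Hence $W_\varepsilon(\beta^{(k)})\to c\otimes1$. If we take $c=0$, then $[\varphi_\varepsilon(h_k),\beta_1^{(k)}]\to0$, so $w(\beta^{(k)})\to0$ for all $w\in\mathcal J_\varepsilon$.

*Step 2: transfer to $M(Q)$.* Since $Q\cong Q\otimes\mathcal Z^{\otimes\infty}$, there are unital homomorphisms $\iota_l:\mathcal Z\to M(Q)$ with $\|[\iota_l(y),e]\|\to0$ for all $y\in\mathcal Z$ and $e\in Q$. Let $\mathcal D\subseteq\ell^\infty(M(Q))$ be the $C^*$-algebra generated by the constant sequences and the sequences $(\iota_l(y))_l$.

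Let $\mathcal N\subseteq\mathcal D$ consist of the strictly null sequences. It is a closed self-adjoint subspace. It is invariant under right multiplication by the generators, because $d_l\iota_l(y)e=d_le\,\iota_l(y)+o(1)$ for bounded $(d_l)$ and $e\in Q$. So $\mathcal N$ is an ideal.

For $x\in M(Q)$ and $e\in Q$,
$$[\iota_l(y),x]e=[\iota_l(y),xe]-x[\iota_l(y),e]\to0,$$
and similarly with $e$ on the left. As $\mathcal Z$ is nuclear, we obtain a unital homomorphism $\Psi:M(Q)\otimes\mathcal Z\to\mathcal D/\mathcal N$ with $\Psi(x\otimes1)=x$.

Let $\beta$ be any tuple within $\varepsilon$ of $a\otimes1$. Lift $\Psi(\beta-a\otimes1)$ to a tuple in $\mathcal D$ of norm at most $\varepsilon$, and add $a$. This gives tuples $b^{(l)}$ in $M(Q)$ within $\varepsilon$ of $a$. For all $w\in\mathcal F$ and $c\in Q$, they satisfy
$$\limsup_l\|(w(b^{(l)})-c)q\|\le\|w(\beta)-c\otimes1\|\,\|q\|.$$
Both assertions now follow from Step 1. ∎

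## 4. Perturbations in continuous-trace algebras

Fix an integer $m\ge0$ and put
$$N=(m+1)^2,\qquad L=(N+2m)^2.$$
An *$m$-module* is a countably generated Hilbert $C(Y)$-module $\mathcal E$, where $Y$ is compact metric, $\dim Y\le m$, and every fibre $H_y$ has dimension greater than $L$. The fibre dimension may vary and may be infinite.

Given a finite set $\Lambda\subseteq\mathbb R$ and $\varepsilon>0$, consider these properties of a pair $(b_0,b_1)$ of self-adjoint operators:

* **(R1)** the pair is irreducible;
* **(R2)** the spectral projection $\chi_\Lambda(b_0)$ has rank at most $m$;
* **(R3)** $\varphi_\varepsilon(b_0)$ is not a scalar.

**Lemma 4.1.** *For each of (R1)–(R3), the set of $(y,b)\in Y\times\mathcal L(\mathcal E)_{\rm sa}^2$ for which $b(y)$ has that property is a $G_\delta$-set. For two such modules, so is the set of $(y,y',b,b')$ for which $b(y)$ and $b'(y')$ have no nonzero intertwiner.*

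*Proof.* Let $(\xi_i)$ be dense in $\mathcal E$. By Kaplansky's density theorem, (R1) is equivalent to the following countable family of open conditions. For each $c$ in a countable dense subset of the unit ball of $\mathcal K(\mathcal E)$, and each $r\ge1$, some noncommutative polynomial $p$ satisfies
$$\|p(b)\|<2,\qquad \|((p(b)-c)\xi_i)(y)\|<1/r\quad(i\le r).$$

The absence of intertwiners means that $1\oplus0$ lies in the von Neumann algebra generated by $b(y)\oplus b'(y')$. This is expressed in the same way.

Property (R2) says that the Gram determinant of any $m+1$ of the vectors $\chi_\Lambda(b_0(y))\xi_i(y)$ vanishes. Each determinant is a pointwise limit of a sequence of continuous functions of $(y,b)$, so its zero set is a $G_\delta$-set.

Property (R3) says that $\xi(y)$ and $(\varphi_\varepsilon(b_0)\xi)(y)$ are linearly independent for some $\xi\in\mathcal E$. This is open. ∎

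The next lemma is a parametrized form of Halmos's density theorem for irreducible operators [Ha]. We write $\Delta^j$ for the $j$-simplex.

**Lemma 4.2.** *Let $H$ be separable with $\dim H>L$, and let $a\in B(H)_{\rm sa}^2$. Let $E$ be an $a_0$-invariant subspace with $\dim E\le N$, and put $V=K(E^\perp)_{\rm sa}\times K(H)_{\rm sa}$.*

*For $j\le m$, the maps $k$ such that $a+k(t)$ satisfies (R1) for all $t$ are dense in $C(\Delta^j,V)$. If $E=0$, one can require (R2) and (R3) as well.*

*Proof.* Call a subset of a Euclidean space *thin* if it lies in a countable union of semialgebraic sets of codimension greater than $m$. Any continuous map from $\Delta^j$ can be approximated by maps avoiding a given thin set: take a smooth approximation and then almost any small translate.

If $S\subseteq\mathbb R^d$ is thin, so is the set of self-adjoint matrices with an eigenvalue list in $S$, because $\dim U(d)/\mathbb T^d=d^2-d$. In particular, for $d>L$, the self-adjoint $d\times d$ matrices failing (R2) or (R3) form a thin set. Indeed, failure of (R2) puts $m+1$ eigenvalues in $\Lambda$. Failure of (R3) puts the eigenvalue list on one of countably many lines.

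*Case 1: $d=\dim H<\infty$.* It remains to show that the reducible pairs are thin in $a+V$. Write $b_0=a_0|_E\oplus h$.

Outside a thin set of $h$, at most $2m$ entries of the eigenvalue list of $h$ coincide with another entry or with an eigenvalue of $a_0|_E$. For such $h$, the multiple eigenspaces of $b_0$ have total dimension at most $N+2m$. So the projections commuting with $b_0$ form a semialgebraic set of dimension at most $L$.

Commuting with a given nontrivial projection imposes at least $2(d-1)$ independent real linear conditions on $b_1$. Hence, for each such $h$, the $b_1$ that make the pair reducible have codimension at least $2(d-1)-L\ge L>m$. All these sets are semialgebraic, so the reducible pairs are thin.

*Case 2: $\dim H=\infty$.* We may make small constant perturbations from $V$. By the Weyl–von Neumann theorem on $E^\perp$, we may assume that $a_0e_i=\lambda_ie_i$ for an orthonormal basis $(e_i)$ that begins with a basis of $E$. We may also assume that the $\lambda_i$ with $i>\dim E$ are distinct and lie outside $\Lambda$.

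By Baire's theorem, we may further assume that every finite square submatrix of $a_1$ with disjoint row and column sets is invertible. Finally, we may assume that all $k(t)$ are supported on $\operatorname{span}(e_1,\dots,e_d)$ for some $d>L$.

Then $b=a+k(t)$ has $b_0=h(t)\oplus\operatorname{diag}(\lambda_i)_{i>d}$. If $E=0$, perturb $h$ to obtain (R2) and (R3).

We check (R1) for a fixed $t$. There is $d'\ge d$ such that $\lambda_i$ is a simple eigenvalue of $b_0$ for all $i>d'$. Let $P$ be a projection commuting with $b_0$ and $b_1$. Then $Pe_i\in\{0,e_i\}$ for $i>d'$. The entries of $b_1$ between distinct such vectors are nonzero. So, after replacing $P$ by $1-P$ if necessary, $Pe_i=0$ for all $i>d'$.

If $\xi\in PH$, then $\xi$ and $b_1\xi$ lie in $\operatorname{span}(e_1,\dots,e_{d'})$. Hence $\langle a_1\xi,e_i\rangle=0$ for $d'<i\le2d'$. The invertibility of the corresponding submatrix gives $\xi=0$. Thus $P=0$. ∎

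The following is a selection theorem of Michael–Uspenskij type (compare [Us]). We include a proof.

**Lemma 4.3.** *Let $Y$ be compact metric with $\dim Y\le m$, let $V$ be a Banach space, and let $G\subseteq Y\times V$ be a $G_\delta$-set. Suppose that $C(\Delta^j,G_y)$ is dense in $C(\Delta^j,V)$ for all $y\in Y$ and $j\le m$. Then the maps with graph in $G$ are dense in $C(Y,V)$.*

*Proof.* By Baire's theorem we may assume that $G$ is open. After a fibrewise translation, it suffices to approximate the zero map. Let $G'=G\cap(Y\times V_0)$, where $V_0$ is a small open ball about $0$.

For $j\le m$, every map $\partial\Delta^j\to G'_y$ extends to a map $\Delta^j\to G'_y$. Indeed, extend it into $V_0$ and approximate the extension by a map into $G'_y$. Then join the two boundary maps by a straight-line homotopy in this open set.

We construct finite sets $\Sigma_0,\dots,\Sigma_m$, starting from $\Sigma_{-1}=\emptyset$. The elements of $\Sigma_j$ are pairs $(\theta,C)$ with $\theta\in C(\Delta^j,V)$, $C\subseteq Y$ closed, and $C\times\theta(\Delta^j)\subseteq G'$.

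Given $\Sigma_{j-1}$ and $y\in Y$, consider the finitely many maps $\partial\Delta^j\to V$ all of whose faces come from pairs $(\theta,C)\in\Sigma_{j-1}$ with $y\in C$. Extend each to a map $\Delta^j\to G'_y$. For $j=0$ this means choosing a point of $G'_y$. Choose an open neighbourhood $U_{j,y}$ of $y$ such that:

* these extensions take values in $G'_{y'}$ for every $y'\in\overline{U_{j,y}}$;
* $U_{j,y}$ misses every $C$ from $\Sigma_{j-1}$ that does not contain $y$.

Take a finite subcover $\mathcal U_j$. Let $\Sigma_j$ consist of the corresponding extensions, paired with the sets $\overline{U_{j,y}}$.

Now choose a finite open cover $(O_i)$ that refines every $\mathcal U_j$ and has order at most $m+1$, meaning that no point lies in more than $m+1$ members. Order the vertices of its nerve. For a simplex $s$, put $O_s=\bigcap_{i\in s}O_i\neq\emptyset$.

We map the nerve into $V$ skeleton by skeleton, so that on each $j$-simplex $s$ the map is given by some $(\theta,C)\in\Sigma_j$ with $O_s\subseteq C$. To extend over $s$, choose $U_{j,y}\in\mathcal U_j$ containing $O_s$. The sets $C$ attached to the faces of $s$ contain $O_s$. They therefore meet $U_{j,y}$, and so contain $y$. Thus the map on $\partial s$ is one of those that we extended at $y$.

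Compose with the map from $Y$ to the nerve given by a subordinate partition of unity. The result has graph in $G'$. ∎

**Proposition 4.4.** *Let $\mathcal E$ be an $m$-module and $a\in\mathcal L(\mathcal E)^2_{\rm sa}$.*

1. *Given $\Lambda$ and $\varepsilon$, there are arbitrarily small $k\in\mathcal K(\mathcal E)_{\rm sa}^2$ such that $(a+k)(y)$ satisfies (R1)–(R3) for all $y$.*
2. *There are arbitrarily small $k\in\mathcal K(\mathcal E)_{\rm sa}^2$ with the following property. For some finite set $\Lambda$, depending on $k$, and for all $y$, the pair $(a+k)(y)$ is irreducible and $\chi_\Lambda((a_0+k_0)(y))$ has rank at least $m+1$.*

*Proof.* *Step 1: general position.* Let $D\subseteq\mathcal K(\mathcal E)$ be a $C^*$-subalgebra whose image at each $y$ is $K(E_y^\perp)$, where $E_y$ is $a_0(y)$-invariant and $\dim E_y\le N$. Put $V=D_{\rm sa}\times\mathcal K(\mathcal E)_{\rm sa}$. Let $G$ be the set of $(y,k)\in Y\times V$ such that $(a+k)(y)$ is irreducible.

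The set $G$ is a $G_\delta$-set by Lemma 4.1. Evaluation at $y$ induces an open surjection from $C(\Delta^j,V)$ onto the corresponding space in Lemma 4.2. So Lemma 4.3 gives arbitrarily small $\kappa\in C(Y,V)$ with graph in $G$.

The formula $k(y)=\kappa(y)(y)$ defines $k\in\mathcal K(\mathcal E)^2_{\rm sa}$ with $\|k\|\le\|\kappa\|$. For all $y$, the pair $(a+k)(y)$ is irreducible and $k_0(y)E_y=0$. When $D=\mathcal K(\mathcal E)$, we can include (R2) and (R3) in the definition of $G$. This proves (1).

*Step 2: approximate eigenvectors.* Given a small $\delta>0$, choose $0<\delta_1<\dots<\delta_N=\delta$ with $L\sqrt{\delta_{i-1}}<\delta_i$. We construct finite families $\mathcal C_1,\dots,\mathcal C_N$ of closed subsets of $Y$. Each has order at most $m+1$, and its interiors cover $Y$. Each $C\in\mathcal C_i$ carries a real number $\lambda_C$ and a continuous unit section $\xi_C$ such that
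$$\|(a_0-\lambda_C)\xi_C\|<\delta_i\ \text{ on }C,\qquad |\langle\xi_C,\xi_{C'}\rangle|<\delta_i\ \text{ on }C\cap C'\quad(C'\in\mathcal C_l,\ l<i).$$

Suppose the earlier families are constructed, and fix $y$. At most $(m+1)N\le L$ earlier sets $C'$ contain $y$. For each of them, let $J_{C'}$ be the closed interval of radius $\sqrt{\delta_{i-1}}$ about $\lambda_{C'}$. The vector $\zeta_{C'}=\chi_{J_{C'}}(a_0(y))\xi_{C'}(y)$ is within $\sqrt{\delta_{i-1}}$ of $\xi_{C'}(y)$.

The components of $\bigcup J_{C'}$ have length less than $2\delta_i$. So there is a locally finite partition of $\mathbb R$ into intervals of length less than $2\delta_i$, with each $J_{C'}$ contained in one part. Since $\dim H_y>L$, the spectral subspace of some part contains a unit vector $\xi$ orthogonal to all $\zeta_{C'}$. Let $\lambda$ be the midpoint of that part. Then $\xi$ and $\lambda$ satisfy the required inequalities at $y$.

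Extend $\xi$ to a local unit section. The inequalities persist on a neighbourhood of $y$ that misses the earlier sets not containing $y$. Refining and shrinking the resulting cover gives $\mathcal C_i$.

*Step 3: exact eigenvectors.* Since $\dim Y\le m$, the covers $\mathcal C_i$ have a common finite open refinement that is a union of $m+1$ families of pairwise disjoint sets. For $1\le i\le N$, let $O_i$ be the union of the family numbered $i$ modulo $m+1$. On each member of that family, use the data of a set in $\mathcal C_i$ containing it. This gives a continuous unit section $\xi_i$ and a locally constant function $\lambda_i$ on $O_i$. Let $\Lambda$ be the finite set of all values of the $\lambda_i$.

Choose compact sets $K_i\subseteq O_i$ that depend only on $i$ modulo $m+1$ and cover $Y$. Every point lies in at least $m+1$ of $K_1,\dots,K_N$. Choose continuous $\rho_i:Y\to[0,1]$ equal to $1$ on $K_i$, with support in $O_i$.

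Starting from $h_0=a_0$, define recursively:

* $\eta_i$, the pointwise normalization of $(1-\rho_{i-1}P_{i-1})\cdots(1-\rho_1P_1)\xi_i$ on $O_i$;
* $P_i$, the field of projections onto $\mathbb C\eta_i$;
* $h_i=h_{i-1}+\rho_i\big[(1-P_i)h_{i-1}(1-P_i)+\lambda_iP_i-h_{i-1}\big]$.

The bracket has norm at most $3\|(h_{i-1}-\lambda_i)\eta_i\|$ at each point. By induction, everything is defined for small $\delta$, and $h_i-a_0\in\mathcal K(\mathcal E)$. Moreover, $\|\eta_i-\xi_i\|$ and $\|h_i-a_0\|$ are $O(\delta)$, with constants depending only on $m$ and $\|a_0\|$.

If $l<i$ and $y\in K_l\cap O_i$, then $\eta_i(y)\perp\eta_l(y)$. Indeed, the factor $1-\rho_lP_l$ produces a vector orthogonal to $\eta_l(y)$. By induction on $i$, the later factors add only vectors orthogonal to $\eta_l(y)$.

On $K_l$ we have $h_l\eta_l=\lambda_l\eta_l$, and by this orthogonality the later corrections annihilate $\eta_l$ there. Consequently
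$$E_y=\operatorname{span}\{\eta_l(y):y\in K_l\}$$
is spanned by eigenvectors of $h_N(y)$ with eigenvalues in $\Lambda$, and $m+1\le\dim E_y\le N$.

*Step 4: restoring irreducibility.* Let $D$ consist of the $k\in\mathcal K(\mathcal E)$ with $k(y)E_y=k(y)^*E_y=0$ for all $y$. We claim that its image at $y$ is $K(E_y^\perp)$.

Extend a given vector of $E_y^\perp$ to a section. Near $y$, project it onto the orthogonal complement of the linearly independent sections $\eta_l$ with $y\in K_l$. Then cut it off in a neighbourhood of $y$ that misses the other $K_l$. The resulting section is everywhere orthogonal to the spaces $E_{y'}$, so its rank-one operator lies in $D$. This proves the claim.

Step 1, applied to $(h_N,a_1)$ and $D$, now gives (2). ∎

## 5. Generic tuples in admissible algebras

Call a factor representation $\pi$ of $A$ *large* if $\pi(A)''$ is infinite-dimensional.

**Theorem 5.1.** *Let $A$ be unital and admissible, and let $n\ge1$. For generic $b\in A_{\rm sa}^{n+1}$, the algebra $B=C^*(1,b)$ has these properties:*

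1. *$\pi(B)''=\pi(A)''$ for every large factor representation $\pi$;*
2. *disjoint large factor representations of $A$ have disjoint restrictions to $B$.*

*Proof.* Rescaling $b$ does not change $B$, so it suffices to work in the ball $\|b\|<1$. As $A$ is separable, only countably many pieces $Q_\alpha$ are nonzero.

**Charts and blocks.** An *$m$-chart* is a quotient $\mathcal K(\mathcal E)$ of a piece of kind (b), where $\mathcal E$ is an $m$-module over a compact subset $Y$ of its spectrum.

Every point of that spectrum has a neighbourhood on which some element of the piece is a field of rank-one projections. Over compact subsets of this neighbourhood, the piece therefore has the form $\mathcal K(\mathcal E)$. Also, the irreducible representations of dimension greater than a given number form an open set. So we can fix a countable family of charts with the following property: each infinite-dimensional irreducible representation of a piece of kind (b) has, for every sufficiently large $m$, a neighbourhood basis of $m$-charts from the family.

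A *block* is one of these charts or a piece of kind (a). A block $D$ coming from $Q_\alpha$ has a canonical unital homomorphism $\sigma_D:A\to M(D)$ with $\sigma_D(I_{\alpha+1})=D$ and $\sigma_D(I_\alpha)=0$.

Call two blocks *separate* if they come from different pieces, or are charts over disjoint subsets of the same spectrum. For separate blocks $D,D'$, after possibly interchanging them, there is an ideal $I\subseteq A$ with
$$\sigma_D(I)=D,\qquad\sigma_{D'}(I)=0.\tag{$*$}$$

**Lifting claim.** *Let $D,D'$ be separate. Every self-adjoint $(k,k')\in M(D)\oplus M(D')$ of norm at most $\varepsilon$ is a strict limit of images of self-adjoint elements of $A$ of norm at most $\varepsilon$. The same holds for a single block.*

By strict density we may assume $k\in D$ and $k'\in D'$. Lift them to $\tilde k,\tilde k'\in A_{\rm sa}$ of norm at most $\varepsilon$. This settles the case of one block. For two blocks, use
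$$e^{1/2}\tilde ke^{1/2}+(1-e)^{1/2}\tilde k'(1-e)^{1/2},$$
where $e$ runs through an approximate unit of the ideal in $(*)$.

We now impose countably many conditions on $b$ and show that each defines a dense $G_\delta$-set.

**(I) One or two $\mathcal Z$-stable blocks.** Let $D$ be a block of kind (a), or the direct sum of two distinct ones, with canonical map $\sigma:A\to M(D)$. Fix a strictly positive $q\in D$. For $c$ in a countable dense set of positive contractions of $D$ and $r\ge1$, we require a contraction $w\in\mathcal F$ with
$$\|(w(\sigma(b))-c)q\|<1/r.$$
This condition is open. It is dense by Proposition 3.3(1), the lifting claim, and strict continuity of $w$.

These conditions imply that $\pi(\sigma(B))''=\pi(D)''$ for every nondegenerate representation $\pi$ of $D$, extended to $M(D)$.

**(II) One chart.** We require $(b_0,b_1)$ to be irreducible at every point of $Y$. This is a $G_\delta$-condition by Lemma 4.1 and compactness of $Y$. It is dense by Proposition 4.4(1).

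**(III) Two separate $m$-charts, with the same $m$.** We require that $(b_0,b_1)(y)$ and $(b_0,b_1)(y')$ have no nonzero intertwiner, for all $y\in Y$ and $y'\in Y'$. This is again a $G_\delta$-condition.

For density, arrange $(*)$. First perturb the tuple so that the conclusion of Proposition 4.4(2) holds on $D'$, for some $\Lambda$. Then perturb it by elements of $I$ so that (R1) and (R2) hold on $D$ for this $\Lambda$. The second perturbation changes nothing on $D'$. The pairs at $y$ and $y'$ are now irreducible, and $\chi_\Lambda(b_0)$ has different ranks in them. So they have no nonzero intertwiner.

**(IV) A $\mathcal Z$-stable block $D$ and a chart $D'=\mathcal K(\mathcal E)$.** Fix strictly positive $q\in D$ and $q'\in D'$. For each $r\ge1$, we require a contraction $w\in\mathcal F$ with
$$\|w(\sigma_D(b))q\|<1/r,\qquad\|(1-w(\sigma_{D'}(b)))q'\|<1/r.$$
This condition is open. For density, take a tuple $a$ and $0<\varepsilon<1-\|a\|$. By Proposition 4.4(1), there is a tuple $b'$ in $M(D')$ within $\varepsilon$ of $\sigma_{D'}(a)$ whose first two entries satisfy (R1) and (R3) everywhere.

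At each $y$, the operator $\varphi_\varepsilon(b_0'(y))$ is nonscalar and commutes with $b'_0(y)$. By irreducibility it does not commute with $b'_1(y)$. Hence $\mathcal J_\varepsilon$ acts nontrivially, and therefore nondegenerately, on each $H_y$.

Let $(w_s)$ be an increasing approximate unit of $\mathcal J_\varepsilon$. For $\xi\in\mathcal E$, the continuous functions $\langle\xi,(1-w_s(b'))\xi\rangle$ decrease pointwise to $0$. By Dini's theorem they converge uniformly, so $w_s(b')q'\to q'$. Fix $w=w_s$ with $\|(1-w(b'))q'\|<1/r$.

Proposition 3.3(2) gives a tuple $b''$ in $M(D)$ within $\varepsilon$ of $\sigma_D(a)$ with $\|w(b'')q\|<1/r$. The lifting claim then gives a tuple in $A$, within $\varepsilon$ of $a$, that satisfies both inequalities.

These conditions provide contractions in $B$ that tend strongly to $0$ in all nondegenerate representations of $D$, and to $1$ in all those of $D'$. Such representations are therefore disjoint on $B$.

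**Conclusion.** Let $b$ satisfy (I)–(IV), and let $\pi$ be a large factor representation. The first ideal of the series not annihilated by $\pi$ has the form $I_{\alpha+1}$. It acts nondegenerately, because $\pi$ is factorial. So $\pi$ is the canonical extension of a factor representation of $Q_\alpha$.

Pieces of kinds (b) and (c) are of type I. Hence either $Q_\alpha$ is of kind (a), or $\pi$ is a multiple of an infinite-dimensional irreducible representation belonging to a chart. Thus (1) follows from (I) and (II).

For (2), use (I) if both representations come from pieces of kind (a), and (IV) if exactly one does. In the remaining case they belong to separate $m$-charts for a common $m$, and (III) applies. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** By [T2, Theorem 5.5],
$$\gamma(A)=\sup_d\operatorname{gr}_0(A/J_d)=\sup_d\operatorname{gr}(A/J_d).$$
A single self-adjoint element generates a commutative algebra. Together with (F1), this gives
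$$n:=\max\{1,\gamma(A)\}\le\operatorname{gr}_0(A)\le\operatorname{gr}(A).$$

It remains to prove $\operatorname{gr}(A)\le n$ when $n<\infty$. Adjoining a unit preserves admissibility and adjoins a unit to each $A/J_d$. By (F1), we may therefore assume that $A$ is unital.

Quotient maps are open. So a generic $b\in A_{\rm sa}^{n+1}$ generates every $A/J_d$ and satisfies the conclusions of Theorem 5.1. Fix such a $b$ and put $B=C^*(1,b)$. A factor representation that is not large factors through some $A/J_d$. Hence $\pi(B)''=\pi(A)''$ for every factor representation $\pi$.

Let $\omega,\omega'$ be factorial states that agree on $B$, with GNS representations $\pi,\pi'$. Their GNS vectors are cyclic for $B$, so $\pi|_B$ and $\pi'|_B$ are unitarily equivalent. In particular $\pi(A)''\cong\pi'(A)''$. There are two cases.

* If this factor is finite-dimensional, both states factor through some $A/J_d$. They agree because $B$ maps onto $A/J_d$.
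* Otherwise, $\pi$ and $\pi'$ are not disjoint by Theorem 5.1(2), so they are quasi-equivalent. Both states then extend to normal states on $\pi(A)''=\pi(B)''$, and again they agree.

By (F5), $B=A$. Thus $C^*(b)$ is an ideal of codimension at most one. It is not the kernel of a character, because $b$ generates $A/J_1$. Hence $C^*(b)=A$, and $\operatorname{gr}(A)\le n$. ∎

**Proof of Corollary B.** A nonzero separable $\mathcal Z$-stable algebra is admissible and has no finite-dimensional irreducible representations. So Theorem A gives $\operatorname{gr}_0=\operatorname{gr}=1$. The elements $b_0+ib_1$ arising from generating pairs form a dense $G_\delta$-set.

In general, $A\otimes\mathcal Z$ is the inductive limit of the algebras $A_0\otimes\mathcal Z$ with $A_0\subseteq A$ separable. By (F1), $\operatorname{rr}(A\otimes\mathcal Z)\le\operatorname{gr}(A\otimes\mathcal Z)\le1$. Noncommutative algebras have generator rank at least one [T1, Proposition 5.7]. ∎

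**Proof of Corollary C.** A type I algebra has a composition series with continuous-trace pieces [Di, 4.5.5]. Their spectra are locally closed in $\operatorname{Prim}(A)$, Hausdorff and $\sigma$-compact. By the countable sum theorem, their dimensions are bounded by the topological dimension of $A$. So $A$ is admissible. ∎

**Proof of Theorem D.** Real rank does not increase in quotients, which gives the lower bound. For the upper bound, we may assume that $A$ is unital and $n=\max\{1,s\}$ is finite. For generic $b\in A_{\rm sa}^{n+1}$, Theorem 5.1(1) holds and $\sum_jb_j^2$ is invertible in every $A/J_d$.

Suppose $\sum_jb_j^2$ is not invertible in $A$. Then some pure state vanishes on it, and every $b_j$ annihilates the corresponding GNS vector. In a finite-dimensional representation this contradicts invertibility in some $A/J_d$. In an infinite-dimensional one it contradicts Theorem 5.1(1). Hence $\operatorname{rr}(A)\le n$. ∎

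## 7. The dimension hypothesis cannot be dropped

The following example uses Euler classes in the manner of Villadsen [Vi]; see also [ELN1].

**Proposition 7.1.** *For each $n\ge1$ there is a separable continuous-trace algebra $A$ with no finite-dimensional irreducible representations and with $\operatorname{gr}(A)>n$.*

*Proof.* Let $X=(\mathbb{CP}^n)^{\mathbb N}$, and let $\ell_i$ be the pullback of the tautological line bundle from the $i$-th factor, $i\ge1$. Put
$$\mathcal E=C(X)\oplus\bigoplus_i\Gamma(\ell_i),\qquad A=\mathcal K(\mathcal E).$$
Let $e\in A$ be the projection onto the first summand.

Let $b$ be a tuple in $A$ with $\|b_0-e\|<1/4$. The spectral projection $\chi_{(1/2,\infty)}(b_0)$ is within $1/2$ of $e$. After conjugating $b$ by a unitary in $\widetilde A$, we may assume that this projection equals $e$. Then $b_0$ commutes with $e$.

For $1\le j\le n$, the components of $(1-e)b_je$ are sections $s_{ij}$ of $\ell_i$. Over $(\mathbb{CP}^n)^r$, the bundle $\bigoplus_{i\le r}\ell_i^{\oplus n}$ has Euler class $\prod_{i\le r}c_1(\ell_i)^n\ne0$. So the sections $s_{ij}$ with $i\le r$ have a common zero in $X$. By compactness, all the $s_{ij}$ vanish at some $x\in X$.

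The nontrivial projection $e(x)$ then commutes with every $b_j(x)$, so $b$ does not generate $A$. Hence $\operatorname{gr}(A)\ge\operatorname{gr}_0(A)>n$. ∎
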